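# On the unobstructedness of Schubert varieties of type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the second cotangent cohomology $T^2$ vanishes for every Schubert variety of type A. Hence matrix Schubert varieties, Kazhdan–Lusztig varieties and type A quiver loci are unobstructed. The proof filters the normal module by explicit radical ideals, one for each box of the Rothe diagram. As an application, we show that the subvarieties of a flag variety in a given Schubert class form a smooth irreducible projective variety. We also compute the deformation space of each Schubert variety in terms of its permutation.

## 1. Introduction

Rigidity criteria decide whether a variety has nontrivial first order deformations. To understand its deformations, one must also know which of them extend to higher order. We show that for Schubert varieties of type A all of them do, both locally and globally. We work over $\mathbb C$.

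### 1.1. Varieties arising from permutations

Identify $w\in S_n$ with the matrix having a $1$ in each position $(p,w(p))$. These positions are the *dots* of $w$. Let $r_w(p,q)$ be the rank of the northwest $p\times q$ block of $w$, and let $B_-$ and $B_+$ be the lower and upper triangular groups. Put
$$X_w=\{x\in GL_n \mid \operatorname{rank}x_{[p]\times[q]}\le r_w(p,q)\text{ for all }p,q\}.$$
This is the closure of $X_w^\circ=B_-wB_+$. Its image $\mathcal X_w$ in $\mathrm{Fl}_n=B_-\backslash GL_n$ is a *Schubert variety* of codimension $\ell(w)$.

The same rank conditions on all $n\times n$ matrices define the *matrix Schubert variety* [Fu]. Up to an affine factor, these include the generic and one-sided ladder determinantal varieties. In particular, they include the toric variety of a complete bipartite graph from which a complete bipartite subgraph has been removed.

### 1.2. Earlier work

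The rigidity of those toric varieties was determined by Portakal [P1], extending a result of Bigdeli, Herzog and Lu [BHL]. She later treated all toric matrix Schubert varieties [P2]. Deformations of special Schubert varieties and of generic determinantal rings go back to Kleiman and Landolfi [KlL] and Svanes [Sv]; see also [Bu], [BV, §15] and [KM]. Herzog [He] proved the vanishing of $T^2$ for reduced Cohen–Macaulay rings of codimension two and reduced Gorenstein rings of codimension three.

On the global side, Chary, Kannan and Parameswaran [CKP] proved that Bott–Samelson varieties are unobstructed. Whether a Schubert class is represented only by translates of the Schubert variety is studied in [Ho], [Cos], [RT] and [DL]. We know of no earlier result on the obstructions of an arbitrary singular Schubert variety.

### 1.3. Studying deformations in terms of permutations

Our main result is the following.

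**Theorem 3.9.** *Every Schubert variety of type A has $T^2=0$ at all of its points. The same holds for matrix Schubert varieties, and for Kazhdan–Lusztig varieties, Richardson varieties and quiver loci of type A. In particular, all these singularities are unobstructed.*

In Section 2 we attach to each box $\alpha$ of the Rothe diagram of $w$ a union $Y_\alpha\subset X_w$ of Schubert varieties of codimension one and two. In Theorem 3.8 we prove that the normal module of $X_w$ has a filtration whose quotients are the ideals of the $Y_\alpha$. The vanishing of $T^2$ then comes from a connectedness property of these unions.

The filtration also controls the global deformations. In Definition 4.1 we introduce an integer $d(w)$, which counts certain subsets of $[n]$.

**Theorem 4.2.** *The normal sheaf of $\mathcal X_w\subset\mathrm{Fl}_n$ has no higher cohomology. The Hilbert scheme of $\mathrm{Fl}_n$ is smooth of dimension $d(w)$ at $\mathcal X_w$. The versal deformation space of the abstract variety $\mathcal X_w$ is smooth of dimension $d(w)-\dim GL_n/P_w$, where $P_w$ is the stabilizer of $\mathcal X_w$.*

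**Theorem 4.3.** *The subvarieties of $\mathrm{Fl}_n$ homologous to $\mathcal X_w$ form a connected component of the Hilbert scheme. It is a smooth irreducible projective variety of dimension $d(w)$.*

Both statements also hold in Grassmannians and partial flag varieties.

## 2. Characterization of the locus attached to a box

### 2.1. Schubert varieties

Fix $w$ and write $X=X_w$ and $X^\circ=X_w^\circ$. Unless stated otherwise, a dot means a dot of $w$. For dots $c=(c_1,c_2)$ and $d=(d_1,d_2)$, write $c\to d$ if $c$ is northwest of $d$, and $c\prec d$ if $c$ is southwest of $d$.

For $u\in S_n$ put $\delta_u=r_w-r_u$, a function of the *cell* $(p,q)$. Then $X_u\subseteq X_y$ if and only if $\delta_u\ge\delta_y$, and in this case we write $y\le u$.

If $c\to d$, let $w^{cd}$ be obtained by exchanging the columns of $c$ and $d$. Its function $\delta$ is the indicator of $[c_1,d_1)\times[c_2,d_2)$. We call $c\to d$ a *cover* if there is no dot $e$ with $c\to e\to d$. The covers give the components of $X\setminus X^\circ$.

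If the rectangle $(p,p']\times(q,q']$ contains no dot, then counting the dots of $u$ in it gives
$$\delta_u(p,q)+\delta_u(p',q')\le\delta_u(p,q')+\delta_u(p',q).\tag{2.1}$$

We use the following known facts.

- **(F1)** $X$ is normal and Cohen–Macaulay. Scheme-theoretic intersections of unions of Schubert varieties are reduced [Ra], [BK].
- **(F2)** $X$ is smooth in codimension two and has only hypersurface singularities in codimension three [Ma], [Co].
- **(F3)** Let $y\ge w$ be obtained by rearranging a set of dots, and suppose that $\delta_y$ vanishes at all other dots. Then the codimension of $X_y$ in $X$, and the transversal singularity of $X$ at $y$, are unchanged when the rows and columns of the other dots are deleted [WY].
- **(F4)** Every edge of the polytope $\operatorname{conv}\{(z(1),\dots,z(n))\mid w\le z\le u\}$ joins two permutations of which one covers the other [TW].

### 2.2. Description of the components

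The Rothe diagram $D(w)$ consists of the *boxes* $\alpha=(i,j)=(b_1,a_2)$, one for each pair of dots $a\prec b$. We identify a box with its pair.

Fix a box $\alpha$. Row $i$ and column $j$ divide the dots other than $a,b$ into four sets $\mathsf{NW},\mathsf{NE},\mathsf{SW},\mathsf{SE}$. Put $r=|\mathsf{NW}|=r_w(i,j)$. Write
$$\mathsf{SE}=\mathsf M\sqcup\mathsf{SE}_a\sqcup\mathsf{SE}_b\sqcup\mathsf{SE}_{ab},$$
according to whether a dot is southeast of neither $a$ nor $b$, of $a$ only, of $b$ only, or of both. Put $\mathsf S=\mathsf{SW}\cup\mathsf M\cup\mathsf{NE}$. If $c\to s$ with $s\in\mathsf S$, then $c\in\mathsf{NW}\cup\mathsf S$.

For $c\in\mathsf{NW}$ and $d\in\mathsf{SE}\setminus\mathsf M$, define a permutation $y(c,d)$ by rearranging dots as follows.

| $d$ lies in | dots | old pattern | new pattern |
|---|---|---|---|
| $\mathsf{SE}_a$ | $c,a,d$ | $123$ | $312$ |
| $\mathsf{SE}_b$ | $c,b,d$ | $123$ | $231$ |
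| $\mathsf{SE}_{ab}$ | $c,b,a,d$ | $1324$ | $3412$ |

In each case $\delta_{y(c,d)}$ is the indicator of
$$\mathcal R(c,d)=\big([c_1,\min(a_1,d_1))\times[c_2,\min(b_2,d_2))\big)\ \cup\ \big([i,d_1)\times[j,d_2)\big).$$
We call $(c,d)$ *empty* if $\mathcal R(c,d)$ contains no dot outside $\{c,a,b\}$. By (F3), $X_{y(c,d)}$ then has codimension $2$, $2$ and $3$ in $X$ in the three cases.

**Definition 2.1.** We attach the following reduced subvarieties of $X$ to $\alpha$.

1. $\Delta$ is the union of the divisors $X_{w^{cs}}$, for the covers $c\to s$ with $c\in\mathsf{NW}$ and $s\in\mathsf S$.
2. $\Sigma$ is the locus where the northwest $i\times j$ block has rank less than $r$.
3. $\Gamma$ is the union of the $X_{y(c,d)}$, for the empty pairs with $d\in\mathsf{SE}_a\cup\mathsf{SE}_b$.
4. $Y_\alpha=\Delta\cup\Gamma$.

Every $y(c,d)$ lies in $\Sigma$, because $(i,j)\in\mathcal R(c,d)$.

**Example 1.** For $w=14235$, the variety $X$ is defined by the $2$-minors of the northwest $2\times3$ block. The boxes are $(2,2)$ and $(2,3)$. The locus $Y_{(2,2)}=\{x_{11}=x_{12}=x_{21}=x_{22}=0\}$ has codimension two, and $Y_{(2,3)}=\{x_{11}=x_{21}=0\}$ is a divisor.

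**Lemma 2.2.** *Put $\sigma(z)=\sum_{s\in\mathsf S}z(s_1)$. A permutation $u\ge w$ lies in $\Delta$ if and only if $\sigma(z)<\sigma(w)$ for some $z\in[w,u]$. In particular, $u\in\Delta$ if $\delta_u\ge1$ on $[c_1,s_1)\times[c_2,s_2)$ for some $c\to s$ with $c\in\mathsf{NW}$ and $s\in\mathsf S$.*

*Proof.* We have $\sigma(w^{cd})<\sigma(w)$ exactly when $c\in\mathsf{NW}$ and $d\in\mathsf S$. If a vertex of a polytope does not minimize a linear function, then some adjacent vertex has a smaller value. Now apply (F4). ∎

**Proposition 2.3.** *Every component of $\Sigma$ not contained in $\Delta$ is of the form $X_{y(c,d)}$ for an empty pair $(c,d)$.*

*Proof.* Let $X_u$ be such a component. We first construct a saturated chain from $w$ to $u$.

Suppose that we have reached $z\le u$, where $z$ has $r$ dots in the $i\times j$ block and arises from $w$ by rearranging $\mathsf{NW}\cup\{a,b\}$. The minor on the rows and columns of these $r$ dots is invertible on $X_z^\circ$ and vanishes at $u$. Hence it vanishes on a boundary divisor $X_{z'}\subset X_z$ through $u$. Thus $z'$ exchanges the columns of a dot of $z$ inside the block and one outside.

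The outside dot is not in $\mathsf S$, by Lemma 2.2. If it lies in the row of $a$ or the column of $b$, we replace $z$ by $z'$ and continue. Otherwise it is some $d\in\mathsf{SE}\setminus\mathsf M$. Then $z'\in\Sigma$, so $z'=u$.

Thus $u$ arises by rearranging $\mathsf{NW}\cup\{a,b,d\}$. Of the new dots, $r-1$ lie in the block. Two lie below the block, in the rows $a_1$ and $d_1$, and two lie to its right, in the columns $b_2$ and $d_2$. Counting dots gives
$$\begin{aligned}\delta_u&=1&&\text{on }[i,d_1)\times[j,d_2),\\ \delta_u(p,q)&=\delta_u(i,q)&&\text{for }i\le p<\min(a_1,d_1),\ q<j,\\ \delta_u(p,q)&=\delta_u(p,j)&&\text{for }p<i,\ j\le q<\min(b_2,d_2).\end{aligned}\tag{2.2}$$

We claim that $\delta_u\ge1$ on $[c_1,i]\times[c_2,j]$ for some $c\in\mathsf{NW}$. Otherwise each dot of $\mathsf{NW}$ is weakly northwest of a zero of $\delta_u$ in the block. Consider the zeros in the block which are maximal in the product order. If $(p',q)$ and $(p,q')$ are consecutive ones, then $(p,p']\times(q,q']$ contains no dot. By (2.1) the cell $(p',q')$ is a zero, contradicting maximality. So there is a single maximal zero, weakly southeast of all of $\mathsf{NW}$. Then $u$ has rank $r$ on the block, which is false.

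By the claim and (2.2), $\delta_u\ge1$ on $\mathcal R(c,d)$. Hence $u=y(c,d)$.

Finally, let $e\notin\{c,a,b\}$ be a dot in $\mathcal R(c,d)$. If $e\in\mathsf S$, then $u\in\Delta$ by Lemma 2.2. If $e\in\mathsf{NW}$ or $e\in\mathsf{SE}\setminus\mathsf M$, then $\mathcal R(e,d)$ or $\mathcal R(c,e)$ is a proper subset of $\mathcal R(c,d)$, and $X_u$ is not a component. So $(c,d)$ is empty. ∎

### 2.3. How the components meet

Two components of $Y_\alpha$ containing $u$ are *adjacent at $u$* if their intersection contains some $X_y\supsetneq X_u$.

**Proposition 2.4.** *Suppose that $X_u$ has codimension at least four in $X$, and that $X$ is singular at $u$.*

1. *If $u\in\Delta$, then each component of $\Gamma$ through $u$ is adjacent to a component of $\Delta$.*
2. *If $u\notin\Delta$, then any two components of $\Gamma$ through $u$ are joined by a chain of adjacent components.*

*Proof.* (1) Let $X_y$ be the component. Every $z\in[w,y]$ has $\delta_z\le\delta_y$, so it retains the dots of $\mathsf S$. Hence $\sigma$ is constant on $[w,y]$. By Lemma 2.2, $y$ does not minimize $\sigma$ on $[w,u]$. By (F4), some $y'\le u$ covering $y$ has $\sigma(y')<\sigma(w)$. Then $X_{y'}\subseteq X_y\cap\Delta$, and $X_{y'}$ has codimension three.

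(2) Call $(c,d)$ *active* if it is empty, $d\in\mathsf{SE}_a\cup\mathsf{SE}_b$, and $\delta_u\ge1$ on $\mathcal R(c,d)$. Let $(c,d)$ and $(c',d')$ be active, with regions $\mathcal R$ and $\mathcal R'$. By emptiness, $c$ and $c'$ are equal or comparable under $\prec$. The same holds for $d$ and $d'$ when both lie in $\mathsf{SE}_a$. After transposing, we may assume $d\in\mathsf{SE}_a$.

The following table lists four configurations. In each, rearranging the dots involved gives a permutation $y$ which lies in both components.

| | configuration | patterns of $w$ and $y$ | $\delta_y$ | codim. |
|---|---|---|---|---|
| (i) | $c'\prec c$, $\ d'=d$ | $2134,\ 4213$ | $1_{\mathcal R\cup\mathcal R'}$ | 3 |
| (ii) | $c'=c$, $\ d\ne d'\in\mathsf{SE}_a$ | $1243,\ 4132$ | $1_{\mathcal R\cup\mathcal R'}$ | 3 |
| (iii) | $c'=c$, $\ d'\in\mathsf{SE}_b$ | $14523,\ 45312$ | $1_{\mathcal R\cup\mathcal R'}$ | 4 |
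| (iv) | $c'\prec c$, $\ d'\in\mathsf{SE}_b$ | $215634,\ 456123$ | $1_{\mathcal R}+1_{\mathcal R'}$ | 4 |

Fact (F3) applies in each case. It shows that $X$ is smooth at $y$ in (iii) and (iv). Indeed, $X_{14523}$ is given by rank at most one on the $3\times3$ block, and $45312$ has rank one there. The variety $X_{215634}$ is given by $x_{11}=0$ and rank at most two on the $4\times4$ block. At $456123$ this block has ones in the positions $(1,4)$ and $(4,1)$, so the rank locus is smooth there, with $x_{11}$ as a local coordinate.

Hence $y\ne u$ in all four cases, and the two components are adjacent whenever $\delta_u\ge\delta_y$. This inequality is automatic in (i)–(iii).

Suppose that $d'\in\mathsf{SE}_a$, and say $c'\preceq c$. Then $\mathcal R(c',d)\subseteq\mathcal R\cup\mathcal R'$, so $(c',d)$ is active. We conclude by (i) and (ii).

Suppose that $d'\in\mathsf{SE}_b$ and $c\preceq c'$. Again $\mathcal R(c',d)\subseteq\mathcal R\cup\mathcal R'$, and we conclude by (i) and (iii).

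There remains configuration (iv). Here $\mathcal R(c,d')\subseteq\mathcal R\cup\mathcal R'\cup\mathcal B$, where
$$\mathcal B=[c_1,c_1')\times[d_2,b_2).$$
Any dot in $\mathcal B$ belongs to $\mathsf{NE}$. If $\delta_u\ge1$ on $\mathcal B$, then $\mathcal B$ contains no dot by Lemma 2.2. So $(c,d')$ is active, and we conclude by (iii) and the transpose of (i).

Otherwise choose a zero $(p_0,q_0)\in\mathcal B$ of $\delta_u$ with $q_0$ minimal. By Lemma 2.2, $\mathcal B$ has no dot in a column $\le q_0$. Let $(p,q)$ be a cell of $\mathcal R\cap\mathcal R'=[c_1',d_1')\times[c_2,d_2)$. The rectangle $(p_0,p]\times(q,q_0]$ then contains no dot, and (2.1) gives
$$\delta_u(p,q)\ge\delta_u(p_0,q)+\delta_u(p,q_0)\ge2.$$
Thus $\delta_u\ge1_{\mathcal R}+1_{\mathcal R'}$, and the two components are adjacent. ∎

## 3. On the normal module of a Schubert variety

We now relate the loci $Y_\alpha$ to deformations. The main step is Proposition 3.6, which constructs normal vector fields on a Bott–Samelson resolution.

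### 3.1. Deformation theory

Let $R=A/I$ be a domain, where $A$ is a smooth $\mathbb C$-algebra. The *normal module* $N=\operatorname{Hom}_A(I,R)$ parametrizes the embedded first order deformations. The obstructions to lifting deformations lie in
$$T^2_R=\operatorname{Ext}^1_R(I/I^2,R).$$
The formation of $T^2$ commutes with smooth pullback.

**Lemma 3.1.** *Suppose that $R$ is Cohen–Macaulay and a local complete intersection in codimension three. If $N$ satisfies Serre's condition $(S_3)$, then $T^2_R=0$.*

*Proof.* Localize at a minimal prime of the support of $T^2_R$. It has height at least four. Dualizing a free resolution $F_\bullet$ of $I/I^2$, we get $T^2_R=C/B$ with $C=\ker(F_1^*\to F_2^*)$ and $B\cong F_0^*/N$. The module $C$ is torsion free, and $B$ has depth at least two. Hence the finite length module $C/B$ is zero. ∎

From now on $A=\mathbb C[GL_n]$, $R=\mathbb C[X]$, and $K$ is the fraction field of $R$.

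### 3.2. A filtration of the normal module

A matrix $\theta$ acts on functions as the derivation $\sum\theta_{pq}\,\partial/\partial x_{pq}$. Every element of $\operatorname{Hom}(I,K)$ is induced by some $\theta\in M_n(K)$.

Write a point of $X^\circ$, possibly the generic point, as $x=b_-wb_+$. For each dot $c$ put
$$v_c=b_+^{-1}e_{c_2},\qquad f_c=e_{c_1}^{T}b_-^{-1},\qquad \chi_c=(b_-)_{c_1c_1}(b_+)_{c_2c_2}.$$
The function $\chi_c$ does not depend on the factorization. For a set $C$ of dots, put $\chi_C=\prod_{c\in C}\chi_c$.

For a box $c\prec d$, define the *normal coordinate* $\nu_{cd}(\theta)=f_d\theta v_c$. It is the coefficient of $v_d$ in $x^{-1}\theta v_c$. The matrix $\theta$ is tangent to $X^\circ$ exactly when all its normal coordinates vanish. So an element of $\operatorname{Hom}(I,K)$ is the same as a list of normal coordinates. A change of factorization replaces $v_c$ by a combination of the $v_{c'}$ with $c'\preceq c$, and $f_d$ by a combination of the $f_{d'}$ with $d\preceq d'$.

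For a box $\alpha=(i,j)$, let $g_\alpha\in I$ be the minor on the rows and columns of $\mathsf{NW}$ together with row $i$ and column $j$. Minors attached to boxes in this way are also used in [UW].

The $i\times j$ block of $x$ has rank $r$, and its minor on $\mathsf{NW}$ is $\pm\chi_{\mathsf{NW}}$. Its kernel is spanned by the $v_c$ with $c\in\mathsf{SW}\cup\{a\}$. Its left kernel is spanned by the $f_d$ with $d\in\mathsf{NE}\cup\{b\}$. The adjugate of a matrix of corank one is a product of a kernel vector and a left kernel vector. Hence, for a suitable choice of the sign of $g_\alpha$,
$$\theta(g_\alpha)=\chi_{\mathsf{NW}}(b_-)_{ii}(b_+)_{jj}\,\nu_\alpha(\theta)+\sum_\beta k_\beta\,\nu_\beta(\theta).\tag{3.1}$$
Here the $k_\beta$ are independent of $\theta$, and $\beta$ runs over the other boxes in $(\mathsf{SW}\cup\{a\})\times(\mathsf{NE}\cup\{b\})$. All of these are weakly northwest of $\alpha$.

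Order the boxes $(i,j)$ lexicographically. By (3.1),
$$N_\alpha:=\{\varphi\in N\mid\varphi(g_\beta)=0\text{ for }\beta<\alpha\}=\{\varphi\in N\mid\nu_\beta(\varphi)=0\text{ for }\beta<\alpha\}.$$
These saturated submodules filter $N$. The successive quotients are the ideals
$$J_\alpha=\{\varphi(g_\alpha)\mid\varphi\in N_\alpha\}\subseteq R.$$
Translation by $B_-\times B_+$ transports factorizations and preserves normal coordinates. Thus $N_\alpha$ is stable under this group, and by (3.1) so is $J_\alpha$.

**Lemma 3.2.** *We have $J_\alpha\subseteq I(Y_\alpha)$.*

*Proof.* Let $X_y$ be a component of $Y_\alpha$. The submatrix of $y$ which defines $g_\alpha$ has only $r-1$ ones. So all partial derivatives of $g_\alpha$ vanish at $y$. By (F2), $X$ is smooth at $y$, and every $\varphi\in N$ is induced near $y$ by a regular matrix. Hence $J_\alpha$ vanishes at $y$, and by stability it vanishes on $X_y$. ∎

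**Lemma 3.3.** *If $(c,d)$ is an empty pair with $d\in\mathsf{SE}_{ab}$, then $J_\alpha$ is the unit ideal at $y=y(c,d)$.*

*Proof.* Let $\mathcal S$ be the affine space of matrices that agree with $y$ outside $D(y)$. There is a subvariety $\Psi\subset B_-\times B_+$ through the identity such that the action map $\Psi\times\mathcal S\to GL_n$ is an open immersion [KL, Lemma A.4].

The variety $X\cap\mathcal S$ is irreducible of dimension three. It contains every matrix obtained from $y$ by inserting a singular $2\times2$ matrix in the rows $c_1,i$ and the columns $c_2,j$. So it consists of exactly these matrices.

The field $\theta=x_{c_1c_2}^{-1}\,\partial/\partial x_{ij}$ sends the $2\times2$ determinant to $1$ and kills the remaining equations of $X\cap\mathcal S$, which are coordinates. It is therefore a regular normal field on the slice, and $\theta(g_\alpha)=\pm1$.

A general point of the slice has a factorization in which $b_\pm$ involve only the rows and columns of $c,b,a,d$. The only box formed by these four dots is $\alpha$. Hence $\nu_\beta(\theta)=0$ for $\beta\ne\alpha$. Translating $\theta$ by $\Psi$ gives a section of $N_\alpha$ near $y$ whose value on $g_\alpha$ is a unit. ∎

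### 3.3. Divisors on a Bott–Samelson resolution

Fix $\alpha$. We choose total orders $<_0,\dots,<_\kappa$ on the dots, each obtained from the previous one by swapping two neighbors. The first is by increasing column and the last is by decreasing row. Each pair $c\to d$ is swapped exactly once, and no pair $c\prec d$ is swapped. We require that at certain times $m\le m'$ the orders are
$$<_m:\ \ \mathsf{SW},\,a,\,\mathsf{NW},\,\mathsf{SE},\,b,\,\mathsf{NE},\qquad\qquad <_{m'}:\ \ \mathsf{SW},\,a,\,\mathsf{SE},\,\mathsf{NW},\,b,\,\mathsf{NE},$$
with each set listed by increasing column. This is possible because both orders extend $\prec$, and they differ only on pairs which are not yet swapped at time $m$.

Let $Z$ be the variety of tuples $(x,G^0,\dots,G^\kappa)$, where $x\in GL_n$ and the $G^t$ are complete flags in $\mathbb C^n$ such that:

- $G^0$ is the standard flag;
- $G^\kappa_{n-p}$ is the kernel of the first $p$ rows of $x$;
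- $G^{t-1}$ and $G^t$ agree except in the dimension where the $t$-th swap takes place.

The projection $\pi\colon Z\to X$ is the pullback of a Bott–Samelson resolution. Over $X^\circ$, the flag $G^t$ is spanned by the $v_c$ in the order $<_t$.

If $c\to d$ is swapped at step $t$, write $Z_t=Z_{cd}$ for the divisor $G^{t-1}=G^t$. It maps onto $X_{w^{cd}}$ when $c\to d$ is a cover, and it is exceptional otherwise. The $Z_t$ have simple normal crossings. Moreover $K_Z\sim-\sum Z_t$ by [BK, §2.2], since line bundles on $GL_n$ are trivial.

Let $\mathcal L_c^t$ be the graded piece of $G^t$ at the position of $c$. Let $D_c^t$ be the divisor of its rational section $v_c$. For a function $\lambda$ on the dots, put $D^t(\lambda)=\sum\lambda_cD^t_c$.

If $c\to d$ is swapped at step $t$, the natural maps $\mathcal L_c^{t-1}\to\mathcal L_c^t$ and $\mathcal L_d^t\to\mathcal L_d^{t-1}$ have divisor $Z_t$. Hence
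$$D^t(\lambda)-D^{t-1}(\lambda)=(\lambda_c-\lambda_d)Z_{cd}.\tag{3.2}$$
At the two ends we have the principal divisors $D^0_c=-\operatorname{div}(b_+)_{c_2c_2}$ and $D_c^\kappa=\operatorname{div}(b_-)_{c_1c_1}$. Therefore
$$\operatorname{div}\chi_c=\sum_{c\to d}Z_{cd}-\sum_{d\to c}Z_{dc}.\tag{3.3}$$
If $\lambda$ is weakly increasing along $<_t$, then $D^t(\lambda)$ is $\pi$-nef. Indeed, the determinants of the bundles $\mathbb C^n/G^t_k$ are globally generated.

The following use of the Kawamata–Viehweg theorem is in the spirit of [Br2].

**Lemma 3.4.**

1. *Let $L$ be a divisor such that $L+\sum\varepsilon_tZ_t$ is $\pi$-nef, where the rational numbers $\varepsilon_t$ all lie in $[0,1)$ or all lie in $(0,1]$. Then $H^{>0}(Z,L)=0$.*
2. *Let $c<_td$. Suppose that on one side of time $t$, that is, among the earlier steps or among the later steps, one of the following holds:*
   - *$c$ is swapped with no $e$ satisfying $c<_te\le_td$;*
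   - *$d$ is swapped with no $e$ satisfying $c\le_te<_td$.*

   *Then $H^{>0}(Z,\mathcal Hom(\mathcal L_c^t,\mathcal L_d^t))=0$.*

*Proof.* (1) By (3.3), the divisor of $\prod\chi_c^{-c_2}$ has a positive coefficient on every $Z_t$. Adding or subtracting a small multiple of it, we may assume $0<\varepsilon_t<1$. Then $\sum(1-\varepsilon_t)Z_t$ is a klt boundary, and $L-K_Z-\sum(1-\varepsilon_t)Z_t$ is $\pi$-nef. Since $\pi$ is birational and $X$ is affine, relative Kawamata–Viehweg vanishing applies.

(2) The bundle has class $D^t(\lambda)$ with $\lambda=1_c\cdot(-1)+1_d$. For any $\mu$ and either side of $t$, formula (3.2) gives
$$D^t(\mu)+\sum(\mu_e-\mu_{e'})Z_s\sim0.$$
Here $s$ runs over the steps on that side, and $e<_te'$ is the pair swapped at step $s$.

On the side given in the hypothesis, use $\mu=-1_c-1_{>d}$ in the first case and $\mu=1_d+1_{<c}$ in the second. The coefficients are then $0$ or $1$. On the other side use $\mu'=1_{<c}-1_{>d}$, which gives coefficients $0$, $1$ or $2$.

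Both $\lambda-\mu$ and $\lambda-\mu'$ are weakly increasing. So $D^t(\lambda-\frac23\mu-\frac13\mu')$ is $\pi$-nef, and (1) applies with all $\varepsilon_s\in[0,\frac23]$. ∎

**Lemma 3.5.** *The variety $\Delta$ is Cohen–Macaulay or empty. For $c\in\mathsf{NW}$ and $c\to d$, we have $\pi(Z_{cd})\subseteq\Delta$ if $d\in\mathsf S$, and $\pi(Z_{cd})\subseteq\Sigma$ if $d\in\mathsf{SE}$.*

*Proof.* By (3.3), $\operatorname{div}\chi_{\mathsf S}=E'-E$. Here $E$ is the sum of the $Z_{cs}$ with $c\in\mathsf{NW}$ and $s\in\mathsf S$, and $E'$ is a reduced sum of other $Z_t$. Thus $E\sim_{\mathbb Q}\frac12(E+E')$.

By Lemma 3.4(1), both $-E$ and $K_Z+E$ have no higher cohomology. Grothendieck duality shows that $\pi_*\mathcal O(-E)$ is a maximal Cohen–Macaulay module. This module is the ideal of $\pi(E)$. So $\pi(E)$ is empty or Cohen–Macaulay of pure codimension one, and hence it equals $\Delta$.

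Next, we have $G^0_j=G^m_j$ and $G^\kappa_{n-i}=G^{m'}_{n-i}$. Hence the $i\times j$ block of $x$ has the same rank as the natural map of rank $r$ bundles
$$G^m_j/G^m_{j-r}\longrightarrow G^{m'}_{n-i+r}/G^{m'}_{n-i}.$$
Its determinant has divisor $D^{m'}(1_{\mathsf{NW}})-D^m(1_{\mathsf{NW}})$. By (3.2), this is the sum of the $Z_{cd}$ with $c\in\mathsf{NW}$ and $d\in\mathsf{SE}$. ∎

### 3.4. Construction of normal vector fields

**Proposition 3.6.** *We have $I(\Delta\cup\Sigma)\subseteq J_\alpha$.*

*Proof.* Let $h\in I(\Delta\cup\Sigma)$ be nonzero. Put $\nu=h/\big(\chi_{\mathsf{NW}}(b_-)_{ii}(b_+)_{jj}\big)$ and $\mathsf T=\mathsf{SE}\cup\{a,b\}$.

*Step 1. A section of a line bundle.* By (3.2),
$$D_a^m=D_a^0-\sum_{c\in\mathsf{NW}}Z_{ca},\qquad D_b^m=D_b^\kappa+\sum_{c\in\mathsf{NW}}Z_{cb}.$$
By (3.3), the rational section $v_a\mapsto\nu v_b$ of $\mathcal Hom(\mathcal L_a^m,\mathcal L_b^m)$ therefore has divisor
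$$\operatorname{div}h-\sum_{\substack{c\to d,\ c\in\mathsf{NW}\\ d\notin\mathsf{NW}\cup\{a,b\}}}Z_{cd}.$$
This is effective by Lemma 3.5, so the section is regular.

*Step 2. Moving the flag $G^m$.* Let $\mathfrak b^t$ be the bundle of endomorphisms of $\mathbb C^n$ which preserve $G^t$. Then $\mathfrak{gl}_n/\mathfrak b^t$ is the pullback along $G^t$ of the tangent bundle of the flag variety.

Let $V\subset V'$ be the members of $G^m$ which correspond to $\mathsf{SW}$ and to the complement of $\mathsf{NE}$. Let $\mathcal H$ be the image of $\mathcal Hom(\mathbb C^n/V,V')$ in $\mathfrak{gl}_n/\mathfrak b^m$. It surjects onto $\mathcal Hom(\mathcal L_a^m,\mathcal L_b^m)$. The kernel is filtered by the bundles $\mathcal Hom(\mathcal L_c^m,\mathcal L_d^m)$ with $a\le_mc<_md\le_mb$ and $(c,d)\ne(a,b)$. Lemma 3.4(2) applies to each of them:

- If $c\in\mathsf{NW}$, then up to time $m$ it is swapped with no dot that follows it in $<_m$.
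- If $d\in\mathsf{SE}$, then up to time $m$ it is swapped with no dot that precedes it in $<_m$.
- If $c=a$ and $d\in\mathsf{NW}$, then after time $m$ the dot $a$ is swapped with no dot of $\mathsf{NW}$.
- If $c\in\mathsf{SE}$ and $d=b$, then after time $m$ the dot $b$ is swapped with no dot of $\mathsf{SE}$.

So the section from Step 1 lifts to some $\tau_m\in H^0(Z,\mathcal H)$.

*Step 3. Moving the later flags.* For $t>m$ we inductively choose $\tau_t\in H^0(Z,\mathfrak{gl}_n/\mathfrak b^t)$. We require $(\tau_{t-1},\tau_t)$ to be tangent to the variety of pairs of flags allowed at step $t$. That variety is a $\mathbb P^1$-bundle over the first flag. So the obstruction lies in $H^1(Z,\mathcal Hom(\mathcal L_d^t,\mathcal L_c^t))$, where $c\to d$ is the pair swapped at step $t$. These two dots are neighbors in $<_t$ and are never swapped again. The obstruction vanishes by Lemma 3.4(2).

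Since $X$ is normal and affine, $\tau_\kappa$ is represented by a matrix $\xi\in M_n(R)$. At the generic point, $\xi$ differs from a representative of $\tau_m$ by an element of $\sum_t\mathfrak b^t$. Every order $<_t$ extends $\prec$, so such an element does not affect the normal coordinates.

Hence $\theta=x\xi$ has $\nu_\alpha(\theta)=\nu$. Moreover $\nu_{cd}(\theta)=0$ unless $c,d\in\mathsf{NW}\cup\mathsf T$. No dot of $\mathsf{NW}$ is comparable under $\prec$ with a dot of $\mathsf T$. So the nonzero normal coordinates belong to boxes inside $\mathsf{NW}$ or to boxes inside $\mathsf T$.

*Step 4. Removing the boxes inside $\mathsf{NW}$.* Define $\varphi\in\operatorname{Hom}(I,K)$ by keeping the normal coordinates of $\theta$ on the boxes inside $\mathsf T$, and setting the others to zero. Both $\mathsf{NW}$ and $\mathsf T$ are convex for $\prec$, so $\varphi$ does not depend on the factorization. It is regular on $X^\circ$. We check that it has no pole along the divisor of a cover $c\to d$.

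Let $w(s)$ be the matrix $w$ with $\left(\begin{smallmatrix}s&1\\1&0\end{smallmatrix}\right)$ inserted in the rows and columns of $c,d$. The map
$$B_-\times\mathbb A^1\times B_+\to X,\qquad(b_-,s,b_+)\mapsto b_-w(s)b_+,$$
has image $X^\circ\cup X^\circ_{w^{cd}}$. So it suffices to check regularity after pullback.

Let $P'$ and $P''$ be the coordinate projections onto the columns of $\mathsf T\setminus\{c,d\}$ and of $\{c,d\}$, taken in the basis $b_+^{-1}e_1,\dots,b_+^{-1}e_n$. They are regular on the whole parameter space. For $s\ne0$ we may factor $w(s)$ using only the rows and columns of $c,d$. Then $P'$ and $P''$ are also the corresponding projections in the basis $(v_e)$.

Since $c$ and $d$ do not form a box, the regular matrix $x(\xi P'+P'\xi P'')$ has the same normal coordinates as $\varphi$. So $\varphi$ has no poles, and $\varphi\in N$ by normality.

Every box inside $\mathsf T$ is weakly southeast of $\alpha$. Hence $\varphi\in N_\alpha$, and $\varphi(g_\alpha)=h$ by (3.1). ∎

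**Corollary 3.7.** *The equality $J_\alpha=I(Y_\alpha)$ holds at all smooth points of $X$ and at all points of codimension at most three.*

*Proof.* By Lemma 3.2 and Propositions 2.3 and 3.6, it holds outside the varieties $X_{y(c,d)}$ with $(c,d)$ empty and $d\in\mathsf{SE}_{ab}$. These have codimension three and lie in the singular locus. At their generic points both ideals are the unit ideal, by Lemma 3.3. ∎

### 3.5. Vanishing of the obstructions

**Theorem 3.8.** *For every box $\alpha$ we have $J_\alpha=I(Y_\alpha)$. Moreover, the normal module $N$ satisfies $(S_3)$.*

*Proof.* The locus where one of these statements fails is closed and stable under $B_-\times B_+$. Suppose that it has a component $X_u$. By Corollary 3.7 and (F2), $X_u$ has codimension at least four and $X$ is singular at $u$. Localize at the generic point of $X_u$, and let $\mathfrak m$ be the maximal ideal.

We first show that each $I(Y_\alpha)$ has depth at least three. Since $R$ is Cohen–Macaulay and $Y_\alpha$ is reduced, it suffices to extend every function on the punctured spectrum of $Y_\alpha$.

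Such a function extends to each component, because the components are normal of dimension at least two. If two components are adjacent at $u$, their intersection is reduced and has no isolated point. So the two extensions agree on it, and in particular at the closed point.

Any two components are joined by a chain of adjacent ones. For components of $\Delta$, this follows from Lemma 3.5 and Hartshorne's connectedness theorem. The remaining cases are Proposition 2.4.

Thus all the extensions have the same value at the closed point, and so they agree on all pairwise intersections. By (F1) the ideals of the components generate a distributive lattice. Hence the extensions glue.

Now we show by descending induction on $\alpha$ that $J_\alpha=I(Y_\alpha)$ and $\operatorname{depth}N_\alpha\ge3$. Consider the exact sequence
$$0\to N'\to N_\alpha\to J_\alpha\to0,$$
where $N'$ is the next term of the filtration. The module $N_\alpha$ is reflexive, being saturated in $N$. Also $H^2_{\mathfrak m}(N')=0$ by induction. So $H^1_{\mathfrak m}(J_\alpha)=0$.

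The quotient $I(Y_\alpha)/J_\alpha$ has finite length, by the choice of $u$. It therefore embeds in $H^1_{\mathfrak m}(J_\alpha)$ and is zero. Then $J_\alpha$ has depth at least three, and so does $N_\alpha$.

Both statements thus hold at the generic point of $X_u$, a contradiction. ∎

**Theorem 3.9.** *Every Schubert variety of type A has $T^2=0$ at all of its points. The same holds for matrix Schubert varieties, and for Kazhdan–Lusztig varieties, Richardson varieties and quiver loci of type A.*

*Proof.* For $X_w$ this follows from Lemma 3.1, Theorem 3.8, (F1) and (F2).

Every Schubert variety in a partial flag variety is the image of some $X_w$ under a smooth surjection. So is every matrix Schubert variety, by means of the map $GL_{2n}\to M_n$ which takes the northwest block [Fu].

Kazhdan–Lusztig varieties and type A quiver loci are, up to smooth factors, open subsets of Schubert varieties [KL], [KR]. Richardson varieties are locally products of Kazhdan–Lusztig varieties [KWY], and the vanishing of $T^2$ is preserved by products. ∎

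**Example 2.** Remove from $K_{m,n}$ all edges between two vertex sets $C_1$ and $C_2$. By [P1], the toric variety of the resulting connected graph is not rigid when $(|C_1|,|C_2|)$ is $(1,n-2)$ or $(m-2,1)$. It is a one-sided ladder determinantal variety. By Theorem 3.9, each of its first order deformations extends to all orders.

## 4. Deformations of projective Schubert varieties

We now apply Theorem 3.8 to $\mathcal X_w\subset\mathrm{Fl}_n$. Let $\mathcal I$ be its ideal sheaf and $\mathcal N$ its normal sheaf. Its stabilizer $P_w$ is the parabolic subgroup generated by $B_+$ and the simple reflections $s_q$ with $w^{-1}(q)<w^{-1}(q+1)$.

### 4.1. Cohomology of the normal sheaf

**Definition 4.1.** Let $\alpha=(i,j)$ be a box. A pair $c\to d$ with $c_1<i<d_1$ is *blocking*, unless $c\in\mathsf{NW}$ and $d\in\{a\}\cup\mathsf{SE}_{ab}$.

Put $d_\alpha=0$ if some dot of $\mathsf{NE}$ lies to the left of $b$. Otherwise let $d_\alpha$ be the number of $i$-element subsets $J\subseteq[n]$ such that

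1. $|J\cap[q]|\le r_w(i,q)$ for all $q$, and
2. for each blocking pair $c\to d$, equality holds for at least one $q\in[c_2,d_2)$.

Finally, put $d(w)=\sum_{\alpha\in D(w)}d_\alpha$.

**Theorem 4.2.**

1. *We have $H^{>0}(\mathcal X_w,\mathcal N)=0$ and $\dim H^0(\mathcal X_w,\mathcal N)=d(w)$.*
2. *The Hilbert scheme of $\mathrm{Fl}_n$ is smooth of dimension $d(w)$ at $\mathcal X_w$.*
3. *The versal deformation space of $\mathcal X_w$ is smooth of dimension $d(w)-\dim GL_n/P_w$. In particular, $\mathcal X_w$ is rigid if and only if $d(w)=\dim GL_n/P_w$.*

*Proof.* (1) Let $L_i$ be the line bundle on $\mathrm{Fl}_n$ whose sections are spanned by the minors $p_J$ on the first $i$ rows. On a Schubert variety $\mathcal X_z$ it has no higher cohomology, and the nonzero $p_J$ form a basis of its sections [Ra], [BK]. These are the $p_J$ with $|J\cap[q]|\le r_z(i,q)$ for all $q$. By (F1) and the Mayer–Vietoris sequence, the vanishing and the basis property extend to unions of Schubert varieties.

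Fix $\alpha=(i,j)$. By (3.3), the function $\chi_{\mathsf{NE}}$ has simple poles along the divisors of the covers from $\mathsf{NW}$ to $\mathsf{NE}$. It has simple zeros along the divisors of the covers leaving $\mathsf{NE}$. None of these divisors contains a component of $\Gamma$. Hence $\chi_{\mathsf{NE}}\,I(Y_\alpha)=I(Y_\alpha')$, where $Y'_\alpha$ is the union of

- the variety $\Gamma$,
- the divisors of the covers from $\mathsf{NW}$ to $\mathsf{SW}\cup\mathsf M$, and
- the divisors of the covers leaving $\mathsf{NE}$.

Let $\varphi$ be a $B_-$-invariant local section of $N_\alpha$. By (3.1), the function $\chi_{\mathsf{NE}}\,\varphi(g_\alpha)$ transforms under $B_-$ by the product of the first $i$ diagonal entries. So it is a local section of $L_i$. By Theorem 3.8, the sheaf $\mathcal N$ is filtered by the sheaves $\mathcal I_{Y'_\alpha}\otimes L_i$ on $\mathcal X_w$.

By the first paragraph these sheaves have no higher cohomology. Their sections have a basis consisting of the $p_J$ which vanish on $Y'_\alpha$ but not on $X$. It remains to show that there are $d_\alpha$ of these.

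Suppose that a dot of $\mathsf{NE}$ lies to the left of $b$. Then there is a cover $s\to b$ with $s\in\mathsf{NE}$. Its divisor lies in $Y_\alpha'$, and $r_{w^{sb}}(i,\cdot)=r_w(i,\cdot)$. So there is no such $p_J$.

Otherwise each component $X_z$ of $Y'_\alpha$ comes from a blocking pair $c\to d$, and $\delta_z(i,\cdot)$ is the indicator of $[c_2,d_2)$. So a nonzero $p_J$ vanishes on $X_z$ exactly when condition (2) of Definition 4.1 holds for this pair.

Conversely, every blocking pair whose interval $[c_2,d_2)$ is minimal under inclusion comes from a component. If $c\in\mathsf{NE}$ or $d\in\mathsf{SW}\cup\mathsf M$, take a saturated chain from $c$ to $d$. The step which crosses row $i$ is blocking, so $c\to d$ is itself a cover. In the remaining case $(c,d)$ is empty, since a further dot $e\in\mathcal R(c,d)$ would give a smaller blocking pair $e\to d$ or $c\to e$. This proves (1).

(2) The obstructions lie in $\operatorname{Ext}^1(\mathcal I/\mathcal I^2,\mathcal O_{\mathcal X_w})$. This group vanishes by the local-to-global spectral sequence, since $H^1(\mathcal N)=0$ and the sheaf $T^2$ is zero.

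(3) Let $\mathcal T$ be the restriction of the tangent bundle of $\mathrm{Fl}_n$ to $\mathcal X_w$. Kannan proved that $H^{>0}(\mathcal T)=0$ and that $\mathfrak{gl}_n\to H^0(\mathcal T)$ is surjective [Ka, Lemma 3.5].

Let $\mathbb L$ be the cotangent complex of $\mathcal X_w$. The long exact sequence of the embedding, together with the vanishing in (2), gives
$$\operatorname{Ext}^2(\mathbb L,\mathcal O)=0,\qquad\operatorname{Ext}^1(\mathbb L,\mathcal O)=\operatorname{coker}\big(\mathfrak{gl}_n\to H^0(\mathcal N)\big).$$
The kernel of the last map is the Lie algebra of $P_w$. ∎

### 4.2. The subvarieties in a Schubert class

**Theorem 4.3.** *The subvarieties of $\mathrm{Fl}_n$ homologous to $\mathcal X_w$ form a connected component of the Hilbert scheme. It is a smooth irreducible projective variety of dimension $d(w)$.*

*Proof.* Let $H$ be the connected component containing $\mathcal X_w$. The cycle of a $B_+$-fixed point of $H$ is a sum of Schubert varieties homologous to $\mathcal X_w$, so it equals $\mathcal X_w$. The corresponding subscheme contains $\mathcal X_w$ and has the same Hilbert polynomial. Hence $\mathcal X_w$ is the only fixed point.

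By Borel's fixed point theorem, every nonempty closed $B_+$-stable subset of $H$ contains this point. The singular locus of $H$ is therefore empty, by Theorem 4.2. So is the locus of subschemes which are not integral.

Conversely, Brion proved that a subvariety whose class is a sum of distinct Schubert classes degenerates flatly to a reduced union of Schubert varieties [Br1]. Thus every subvariety homologous to $\mathcal X_w$ belongs to $H$. ∎

**Remark 1.** Theorems 4.2 and 4.3 hold for a Schubert variety in any partial flag variety, where $\mathcal X_w$ is its preimage in $\mathrm{Fl}_n$. Its normal sheaf pulls back to $\mathcal N$ and has the same cohomology. Kannan's lemma and Brion's theorem also cover this case.

**Example 3.** For $w=14235$ as in Example 1, we have $d_{(2,2)}=4$ and $d_{(2,3)}=2$. Since $\dim GL_5/P_w=6$, the corresponding singular Schubert variety in $\mathrm{Gr}(2,5)$ is rigid.

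**Example 4.** The permutation $w=135246$ gives the class $\sigma_{2,1}$ in $\mathrm{Gr}(3,6)$. Its boxes $(2,2)$, $(3,2)$ and $(3,4)$ contribute $9$, $0$ and $5$. So $d(w)=14$, while $\dim GL_6/P_w=12$. The versal deformation space is a smooth surface. The Lagrangian Grassmannians form a $14$-dimensional family in this class. By Theorem 4.3, every subvariety in the class is a limit of them.
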